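\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\inn}{\operatorname{int}}

\begin{document}

\title{Density of entire solutions to the Lagrangian mean curvature equation in critical phase and to the $\sigma_2$ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Runge approximation theorem for the special Lagrangian equation with critical phase in $\R^3$: every solution on a convex domain is a locally uniform limit of entire solutions, and entire solutions obey no growth bound. The same holds when the phase is raised on a compact subset of the domain, and for the equation $\sigma_2(D^2u)=f$ in every dimension $n\geq3$ with an arbitrary smooth $f>0$. In particular, the latter equation always has entire admissible solutions, with no condition on $f$ at infinity. The main ingredient is a family of exact solutions to $\sigma_2(D^2w)=0$, built from holomorphic data, which carry boundary values across a hyperplane.
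\\[1mm]
\textbf{MSC~(2020):} 35J60;~35A01;~35B08.
\end{abstract}

\section{Introduction}

This paper concerns the set of entire solutions to the Lagrangian mean curvature equation
\begin{equation}\label{equ-Lag}
F(D^2u):=\sum_{i=1}^n\arctan\lambda_i(D^2u)=g,
\end{equation}
where $\lambda_i(D^2u)$ are the eigenvalues of the Hessian. The \textit{phase} $g$ is the Lagrangian angle of the graph $(x,Du(x))$. For constant $g$ this graph is volume minimizing, and \eqref{equ-Lag} is the special Lagrangian equation of Harvey--Lawson \cite{HL}. The phase is \textit{critical} if $|g|=\frac{(n-2)\pi}{2}$ and \textit{supercritical} if $|g|>\frac{(n-2)\pi}{2}$.

In supercritical phase, entire solutions are scarce. For constant $g$ they are quadratic polynomials, by Yuan \cite{Yuan}. For phases that converge to a constant faster than $|x|^{-2}$, Liu--Wang--Bao \cite{LWB} constructed exactly one entire solution asymptotic to each quadratic polynomial in a certain class, in analogy with the theory of Caffarelli--Li \cite{CL} for the Monge--Amp\`ere equation. Lei--Li \cite{LL} recently solved the exterior problem with quadratic asymptotics for all constant phases. In these results, the freedom at infinity consists of finitely many parameters.

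The critical phase is much less understood. For $n=2$ the equation is the Laplace equation. For $n=3$ it is the case $f\equiv1$ of
\begin{equation}\label{equ-sigma}
\sigma_2(D^2u):=\sum_{i<j}\lambda_i\lambda_j=f,\qquad \Delta u>0 .
\end{equation}
Entire solutions to \eqref{equ-sigma} with $f\equiv 1$ are known to be quadratic under convexity or growth conditions, see Bao--Chen--Guan--Ji \cite{BCGJ}, Warren--Yuan \cite{WY}, Chang--Yuan \cite{CY} and Shankar--Yuan \cite{SY}. Some condition is needed, since Warren \cite{Warren} found the solution
\begin{equation}\label{equ-Warren}
u=(x_2^2+x_3^2-1)e^{x_1}+\tfrac14e^{-x_1}.
\end{equation}
Li \cite{Li} has now constructed a nonpolynomial entire solution of critical phase in each dimension $n\geq4$, and Tsai--Tsui--Wang \cite{TTW} gave explicit examples of subcritical phase. These examples come from an ansatz or from symmetry. They leave open whether such solutions are exceptional, or whether being entire restricts a solution at all.

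Our first result shows that in dimension three it imposes no local restriction.

\begin{theorem}\label{thm-Lag}
Let $\Omega\subset\R^3$ be a convex open set. Let $g\in C^\infty(\R^3)$ satisfy $\frac\pi2\leq g<\frac{3\pi}2$, with $g=\frac\pi2$ outside a compact subset of $\Omega$. Then for every smooth solution $u$ to \eqref{equ-Lag} in $\Omega$, there are smooth entire solutions $v_j$ to \eqref{equ-Lag} such that
\[
v_j\rightarrow u\quad\text{in }C^\infty_{loc}(\Omega).
\]
Furthermore, given any increasing function $\omega:[0,\infty)\to\R$, each $v_j$ can be chosen so that $\max_{|x|\leq r}v_j\geq\omega(r)$ for all large $r$.
\end{theorem}

\begin{remark}
Take $g\equiv\frac\pi2$. Then every continuous function on the unit sphere is a uniform limit of restrictions of entire solutions. Indeed, solve the Dirichlet problem in the unit ball and apply the theorem to $\lambda^{-2}u(\lambda x)$, with $\lambda<1$ close to $1$. For any constant phase in $(\frac\pi2,\frac{3\pi}2)$, in contrast, the entire solutions form a family of dimension nine.
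\end{remark}

Our second result treats \eqref{equ-sigma} in all dimensions and for all right hand sides.

\begin{theorem}\label{thm-sigma}
Let $n\geq3$, let $f\in C^\infty(\R^n)$ be positive, and let $\Omega\subset\R^n$ be a convex open set. Then every smooth solution to \eqref{equ-sigma} in $\Omega$ is a limit in $C^\infty_{loc}(\Omega)$ of smooth entire solutions to \eqref{equ-sigma}. These can be chosen to grow arbitrarily fast, as in Theorem \ref{thm-Lag}. In particular, \eqref{equ-sigma} has smooth entire solutions for every such $f$.
\end{theorem}

For linear elliptic equations, approximation and existence theorems of this kind are due to Lax \cite{Lax} and Malgrange \cite{Mal}. Their proofs use duality, which is not available here.

The proof has three parts. Firstly, we construct exact solutions $w_m$ to $\sigma_2(D^2w)=0$ from a holomorphic ordinary differential equation. As $m\to\infty$, their Hessians tend to zero on one side of a hypersurface and blow up exponentially on the other side. This hypersurface, which we call the \textit{wall}, is nearly flat and consists of many thin minimal strips meeting along edges. Secondly, we construct bounded solutions $V^m$ to the linearized equation at $w_m$, whose values on the wall approximate any given function. Thirdly, we solve a Dirichlet problem with data close to $w_m+V^m$ beyond the wall, and show by barriers that the solution takes nearly the prescribed values on the wall. This extends a given solution across a hyperplane, for an arbitrary distance and with an arbitrarily small error.

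Several of the ideas have antecedents. The functions $w_m$ generalize the first term of \eqref{equ-Warren}, and their formula resembles the spinor form of the Weierstrass representation. We use the classical fact that the equation $\sigma_2=0$ in $\R^3$ is Legendre dual to the Laplace equation. Oscillating, exponentially varying solutions of a nonlinear equation were used by Wolff \cite{Wolff} to study boundary values of $p$-harmonic functions. Removing one half-space at a time is a standard device in Oka theory \cite{For}.

\begin{remark}
Theorem \ref{thm-sigma} fails for $n=2$, by J\"orgens' theorem. Some hypothesis on $\Omega$ is also needed, because entire solutions that converge on a sphere converge inside it. For $n\geq4$ the critical phase equation is no longer \eqref{equ-sigma}, and we do not know whether Theorem \ref{thm-Lag} extends to those dimensions.
\end{remark}

Sections \ref{sec-w} and \ref{sec-V} contain the constructions of $w_m$ and $V^m$. The extension across a hyperplane is carried out in section \ref{sec-ext}, and both theorems are proved in section \ref{sec-proof}.

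\section{Construction of degenerate solutions}\label{sec-w}

For symmetric matrices, let $|M|^2:=\tr M^2$ and
\[
\sigma_2(M,M'):=\tr M\,\tr M'-\tr(MM'),\qquad \Gamma:=\{M~|~\tr M>|M|\}.
\]
Then $2\sigma_2(M)=(\tr M)^2-|M|^2$, so that $\Gamma=\{\sigma_2>0,\ \tr>0\}$, and
\[
\sigma_2(M+M')=\sigma_2(M)+\sigma_2(M,M')+\sigma_2(M').
\]
The cone $\overline\Gamma$ is convex and contains the nonnegative matrices. By the Cauchy--Schwarz inequality, $\sigma_2(M,M')\geq0$ for $M,M'\in\overline\Gamma$. Hence
\begin{equation}\label{equ-cone}
M\in\Gamma,\ M'\in\overline\Gamma\quad\Longrightarrow\quad M+M'\in\Gamma\ \text{ and }\ \sigma_2(M+M')\geq\sigma_2(M).
\end{equation}
We write $x=(t,z,y)\in\R\times\C\times\R^{n-3}$. For $n=3$ the variable $y$ is absent.

\begin{lemma}\label{lem-exact}
Let $m>0$. Let $Q$ be holomorphic near a closed disc $D$, with $q:=Q'$ nonconstant and $|q|\leq\frac12$ on $D$. Let $(s_1,s_2)$ be a nontrivial solution to
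\begin{equation}\label{equ-ODE}
s_1'=ms_2,\qquad s_2'=mqs_1 .
\end{equation}
Regard functions of $\zeta\in D$ as functions of $z$ through the diffeomorphism $z=\zeta-\overline{Q(\zeta)}$. Set $a:=|s_1|^2$, $b:=|s_2|^2$, $E:=a+b$, and
\[
\lambda:=\frac{\ln E}{m},\quad \rho:=t+\lambda,\quad \mu:=\Delta_\zeta\lambda,\quad
\kappa:=\frac{(1+3|q|^2)a+(3+|q|^2)b}{E}\in[1,4].
\]
Then $\mu\geq0$, and $w:=m^{-2}e^{mt}(a-b)$ satisfies
\begin{equation}\label{equ-w}
\sigma_2(D^2w)=0,\qquad \Delta w=\frac{\kappa e^{m\rho}}{1-|q|^2},\qquad |w|\leq m^{-2}e^{m\rho}.
\end{equation}
In the coordinates $(\rho,\zeta,y)$, the linearized operator $Lv:=\sigma_2(D^2w,D^2v)$ is
\begin{equation}\label{equ-L}
Lv=\frac{e^{m\rho}}{1-|q|^2}\Big(\Delta_\zeta v+\kappa\Delta_yv+\mu\big(v_\rho+m^{-1}v_{\rho\rho}\big)\Big).
\end{equation}
\end{lemma}

\begin{proof}
Note that $E>0$, by uniqueness for \eqref{equ-ODE}. Let $\psi:=a-b$. Since $dz=d\zeta-\bar q\,d\bar\zeta$,
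\[
d\psi=2m\re\big[(s_2\bar s_1-qs_1\bar s_2)\,d\zeta\big]=2m\re\big[s_2\bar s_1\,dz\big].
\]
Thus $\psi_z=ms_2\bar s_1$ and $d\psi_z=m^2(qa\,d\zeta+b\,d\bar\zeta)$. Substituting $d\zeta=(dz+\bar q\,d\bar z)/(1-|q|^2)$, we get
\[
\psi_{zz}=\frac{m^2q(a+b)}{1-|q|^2},\qquad \psi_{z\bar z}=\frac{m^2(|q|^2a+b)}{1-|q|^2}.
\]
Therefore, with derivatives taken in the real coordinates of $z$,
\[
\frac{|D\psi|^2}{m^2}=4ab,\qquad \frac{\Delta\psi}{m^2}=\frac{4(|q|^2a+b)}{1-|q|^2},\qquad
\frac{\det D^2\psi}{m^4}=\frac{4(b^2-|q|^2a^2)}{1-|q|^2}.
\]
Now \eqref{equ-w} follows from
\[
\sigma_2(D^2w)=e^{2mt}\Big(\frac{\psi\Delta\psi-|D\psi|^2}{m^2}+\frac{\det D^2\psi}{m^4}\Big),\qquad
\Delta w=e^{mt}\Big(\psi+\frac{\Delta\psi}{m^2}\Big).
\]

The variable $y$ contributes exactly $\Delta w\,\Delta_yv$ to $Lv$, so it suffices to prove \eqref{equ-L} for $n=3$. Let $M:=D^2w$ and $A:=(\tr M)I-M$, so that $Lv=\tr(AD^2v)$. Since $M\in\overline\Gamma$, we have $A\geq0$. The Cayley--Hamilton theorem and $\sigma_2(M)=0$ give $MAM=-(\det M)I=|\det M|\,I$. Differentiating the equation gives $L(Dw)=0$. Hence, wherever $p=Dw$ is a local coordinate system, the chain rule yields
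\begin{equation}\label{equ-dual}
L=|\det M|\,\Delta_p .
\end{equation}
By the formula for $\psi_z$,
\[
p=m^{-1}e^{\tau}\nu(\zeta),\qquad\text{where }\ \tau:=m\rho,\quad \nu:=\frac{(a-b,\ 2s_1\bar s_2)}{E}\in\mathbb S^2 .
\]
The map $\nu$ is the inverse stereographic projection of $\bar\gamma$, where $\gamma:=s_2/s_1$. It pulls the round metric back to $J|d\zeta|^2$, where
\[
J=\frac{4|\gamma'|^2}{(1+|\gamma|^2)^2}=\Delta_\zeta\ln E=m\mu .
\]
In particular $\mu\geq0$. Since $\gamma'=m(q-\gamma^2)$ and $q$ is nonconstant, $J>0$ on a dense open set. There we have
\[
\Delta_p=m^2e^{-2\tau}\big(\partial_\tau^2+\partial_\tau+J^{-1}\Delta_\zeta\big),\qquad
|\det M|=\frac{m^{-3}e^{3\tau}J}{m^{-1}(1-|q|^2)}.
\]
The second identity is the quotient of the volume elements $dp$ and $dx$ in the coordinates $(\tau,\zeta)$. Together with \eqref{equ-dual}, this proves \eqref{equ-L} on a dense set, and hence everywhere.
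\end{proof}

We now choose the holomorphic data. Fix $R\geq1$, and let
\[
D:=\{|\zeta|\leq R+3\},\qquad \mathcal B:=\{|t|\leq R,\ |z|\leq R,\ |y|\leq R\}.
\]
For large $k$, and for $m$ large depending on $k$, set
\[
\Phi(\zeta):=e^{k(\zeta-R-4)},\qquad Q_m:=\frac k2\Phi^2+\frac{k^2\zeta}{4m^2},\qquad
s_1:=e^{-k\zeta/2}\cosh(m\Phi),
\]
and $s_2:=s_1'/m$. We have $|\Phi|\leq e^{-k}$ on $D$, so we may assume that $|\Phi'|,|Q_m|,|Q_m'|\leq\frac12$ there. Direct differentiation gives
\[
s_2=e^{-k\zeta/2}\Big(\Phi'\sinh(m\Phi)-\frac{k}{2m}\cosh(m\Phi)\Big),\qquad s_1''=m^2Q_m's_1 .
\]
Thus Lemma \ref{lem-exact} applies. We denote the resulting objects by $w_m$, $\lambda_m$, $\rho_m$, $\mu_m$, $\kappa_m$ and $L_m$.

Let also $Q_\infty:=k\Phi^2/2$. For $m\leq\infty$, the contraction principle shows that $z=\zeta-\overline{Q_m(\zeta)}$ has a smooth inverse $\zeta_m(z)$ near $\{|z|\leq R\}$, with values in $\{|\zeta|<R+1\}$. Moreover, $\zeta_m\to\zeta_\infty$ smoothly. In particular, $w_m$ is smooth near $\mathcal B$. The limiting objects are
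\[
\lambda_\infty:=2|\re\Phi|,\qquad \kappa_\infty:=(1+|\Phi'|^2)^2,\qquad \rho_\infty(x):=t+\lambda_\infty(\zeta_\infty(z)).
\]
The nodal set of $\re\Phi$ is the union $Z$ of the lines $\operatorname{Im}\zeta=(j+\frac12)\pi/k$, $j\in\mathbb Z$, and
\[
\mu_\infty:=\Delta_\zeta\lambda_\infty=4k|\Phi|\,\mathcal H^1|_Z .
\]
The wall is $\{\rho_\infty=0\}$. The function $\rho_\infty$ is smooth outside $\Sigma:=\{x~|~\zeta_\infty(z)\in Z\}$.

\begin{lemma}\label{lem-limit}
Fix $k$, and let $m\to\infty$.
\begin{enumerate}[(i)]
\item $\lambda_m\to\lambda_\infty$ uniformly on $D$, and $\rho_m\to\rho_\infty$ uniformly on $\mathcal B$.
\item $|s_2/s_1|\to|\Phi'|$ and $\kappa_m\to\kappa_\infty$ locally uniformly on $D\setminus Z$.
\item Each derivative of $\lambda_m$, $\mu_m$ and $\kappa_m$ is bounded on $D$ by a power of $m$.
\item Outside $\Sigma$, the level sets of $\rho_\infty$ are minimal hypersurfaces. In the coordinates $(\zeta,y)$, their Laplacian is $\kappa_\infty^{-1}\Delta_\zeta+\Delta_y$.
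\end{enumerate}
\end{lemma}

\begin{proof}
The matrix taking $(\cosh m\Phi,\sinh m\Phi)$ to $(s_1,s_2)$ is bounded uniformly in $m$, and its determinant is $e^{-k\zeta}\Phi'\neq0$. Hence $E$ is comparable to
\[
|\cosh m\Phi|^2+|\sinh m\Phi|^2=\cosh(2m\re\Phi),
\]
with constants independent of $m$. This gives (i).

Outside $Z$ we have $\tanh(m\Phi)\to\pm1$, so $b/a\to\beta:=|\Phi'|^2$. Since $|Q_m'|\to\beta$, we find $\kappa_m\to(1+\beta)^3/(1+\beta)$. This is (ii).

By \eqref{equ-ODE}, the derivatives of order $j$ of $s_1$ and $s_2$ are $O(m^j\sqrt E)$, which implies (iii).

Outside $\Sigma$, a level set of $\rho_\infty$ is locally the product of $\R^{n-3}$ with the surface
\[
t=c\pm2\re\Phi(\zeta),\qquad z=\zeta-\overline{Q_\infty(\zeta)} .
\]
These functions are harmonic in $\zeta$. Since $Q_\infty'=\Phi'^2$, the induced metric is
\[
\big(2\re(\Phi'd\zeta)\big)^2+\big|d\zeta-\overline{\Phi'^2d\zeta}\big|^2=(1+|\Phi'|^2)^2|d\zeta|^2 .
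\]
This proves (iv).
\end{proof}

\section{Construction of correctors}\label{sec-V}

This section provides bounded solutions to the linearized equation with nearly arbitrary values on the wall. Outside $\Sigma$, we write $\tr_TM$ for the trace of $M$ on the hyperplane orthogonal to $D\rho_\infty$.

\begin{lemma}\label{lem-V}
Let $\tilde u\in C(\R^n)$ and $\epsilon>0$. For every sufficiently large $k$, there are a Lipschitz function $V$ on $\mathcal B$ and, for large $m$, smooth functions $V^m$ on $\mathcal B$ such that
\begin{enumerate}[(i)]
\item $|V-\tilde u|\leq\epsilon$ on $\mathcal B\cap\{\rho_\infty=0\}$;
\item on $\mathcal B\setminus\Sigma$, $V$ is $C^2$ with bounded Hessian, and $\tr_TD^2V=\tr_TD^2\rho_\infty=0$;
\item $L_mV^m=0$, $V^m\to V$ uniformly, and $|D^2V^m|\leq Cm^C$ with $C$ independent of $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a real polynomial $P(\zeta,y)$ with $|P(\zeta,y)-\tilde u(0,\zeta,y)|\leq\epsilon/3$ for $\zeta\in D$ and $|y|\leq R$. Let $d$ be its degree. Let $\mathcal X$ be the space of polynomials in $y$ of degree at most $d$ with coefficients in $C(D)$, normed by the largest supremum norm of a coefficient.

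Fix $\vartheta\in C_c^\infty(\inn D)$ with $0\leq\vartheta\leq1$ and $\vartheta=1$ on $D':=\{|\zeta|<R+2\}$. For a function or measure $\varphi$, let
\[
N\varphi(\zeta):=\frac1{2\pi}\int\ln|\zeta-\zeta'|\,\vartheta(\zeta')\,\varphi(d\zeta'),
\]
so that $\Delta_\zeta N\varphi=\varphi$ in $D'$. We apply $N$ to polynomials in $y$ coefficient by coefficient.

For $m\leq\infty$, the operator $T_mv:=N(\kappa_m\Delta_yv)$ is bounded on $\mathcal X$ and lowers the degree in $y$. Hence
\[
G_m:=(I+T_m)^{-1}=\sum_{j=0}^d(-T_m)^j
\]
is bounded on $\mathcal X$, uniformly in $k$ and $m$. Let $H_0:=P-N\Delta_\zeta P$, whose coefficients are harmonic in $D'$. Let $H_1\in\mathcal X$, to be chosen below, have harmonic polynomials as coefficients. For $m\leq\infty$, define
\[
V_1^m:=G_mH_1,\qquad V_0^m:=G_m\big(H_0-N(\mu_mV_1^m)\big).
\]
Applying $\Delta_\zeta(I+T_m)$, we find that for $\zeta\in D'$,
\begin{equation}\label{equ-V01}
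(\Delta_\zeta+\kappa_m\Delta_y)V_1^m=0,\qquad (\Delta_\zeta+\kappa_m\Delta_y)V_0^m=-\mu_mV_1^m .
\end{equation}
Finally, set
\[
V^m(x):=V_0^m(\zeta_m(z),y)+\rho_m(x)\,V_1^m(\zeta_m(z),y),\qquad V:=V^\infty .
\]

Firstly, we choose $H_1$ and prove (i). Let $\Psi:=\Delta_\zeta P+\kappa_\infty\Delta_yP$. Its coefficients are bounded in $C^1(D)$ uniformly in $k$. The definitions give
\begin{equation}\label{equ-diff}
V_0^\infty-P=-G_\infty N\big(\Psi+\mu_\infty V_1^\infty\big).
\end{equation}
The set $Z\cap D$ is a finite union of disjoint segments. By Mergelyan's theorem \cite[Theorem 20.5]{Rudin}, every real continuous function on it is a uniform limit of harmonic polynomials. The coefficient of $y^\alpha$ in $V_1^\infty$ is the corresponding coefficient of $H_1$, plus a function that depends only on the coefficients of $H_1$ of higher degree. Choosing the coefficients of $H_1$ in order of decreasing degree, we can therefore arrange that all coefficients of
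\[
4k|\Phi|\,V_1^\infty+\frac\pi k\Psi
\]
are at most $k^{-2}$ in absolute value on $Z\cap D$. Only $O(k)$ lines of $Z$ meet $D$. Hence
\[
N\big(\Psi+\mu_\infty V_1^\infty\big)=N\Big(\Psi-\frac\pi k\Psi\,\mathcal H^1|_Z\Big)+O(k^{-1}).
\]
Up to the factor $2\pi$, the first term on the right is the error in a Riemann sum of mesh $\pi/k$ for the function
\[
c\longmapsto\int_\R\ln|\zeta-\xi-ic|\,(\vartheta\Psi)(\xi+ic)\,d\xi .
\]
This function is Lipschitz, uniformly in $\zeta\in D$ and in $k$, because $\int_\R|c|(\xi^2+c^2)^{-1}d\xi=\pi$ for $c\neq0$. So \eqref{equ-diff} gives $\|V_0^\infty-P\|_{\mathcal X}=O(k^{-1})$. At a point of the wall we have $V=V_0^\infty(\zeta,y)$, and this point is within $O(e^{-k})$ of $(0,\zeta,y)$. Thus (i) holds for all large $k$. From now on $k$ and $H_1$ are fixed.

Secondly, we prove (ii). The function $V_1^\infty$ is smooth. So $N(\mu_\infty V_1^\infty)$ is a finite sum of single layer potentials, with smooth compactly supported densities on straight lines. Such a potential is Lipschitz, and smooth up to the line from either side. The operator $T_\infty$ maps Lipschitz coefficients to $C^2$ coefficients. This gives the stated regularity of $V$.

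On a minimal hypersurface, the tangential trace of the Hessian of a function equals its intrinsic Laplacian. On $\{\rho_\infty=c\}\setminus\Sigma$, the function $\rho_\infty$ is constant, and $V=V_0^\infty+cV_1^\infty$ is harmonic by \eqref{equ-V01} and Lemma \ref{lem-limit}(iv). This proves (ii).

Thirdly, we prove (iii). Equations \eqref{equ-L} and \eqref{equ-V01} give $L_mV^m=0$. The bound on $D^2V^m$ follows from Lemma \ref{lem-limit}(iii) and the estimate $\|N\varphi\|_{C^2(D)}\leq C\|\varphi\|_{C^1(D)}$.

Since $\kappa_m\to\kappa_\infty$ in $L^2(D)$, we have $T_m\to T_\infty$ and $G_m\to G_\infty$ in operator norm. In particular $V_1^m\to V_1^\infty$ in $\mathcal X$. For $v\in C^2(D)$, two integrations by parts give
\begin{equation}\label{equ-parts}
\|N(v\mu_m)-N(v\mu_\infty)\|_{C(D)}\leq C\|v\|_{C^2(D)}\|\lambda_m-\lambda_\infty\|_{C(D)}\rightarrow0 .
\end{equation}
Thus $N\mu_m$ is uniformly bounded, and so is $\int\vartheta\mu_m=\int\lambda_m\Delta\vartheta$. As $\mu_m\geq0$ and the logarithmic kernel is bounded above on $D\times D$, it follows that
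\[
\sup_m\sup_{\zeta\in D}\int\big|\ln|\zeta-\zeta'|\big|\,\vartheta(\zeta')\,\mu_m(d\zeta')<\infty .
\]
Hence $N(\mu_m(V_1^m-V_1^\infty))\to0$. Together with \eqref{equ-parts} for the coefficients of $V_1^\infty$, this shows that $V_0^m\to V_0^\infty$ in $\mathcal X$. Therefore $V^m\to V$ uniformly on $\mathcal B$.
\end{proof}

\section{Extension across a hyperplane}\label{sec-ext}

We treat the two equations together. Hereinafter, a \textit{solution} is a smooth solution to the equation of Theorem \ref{thm-Lag} or to that of Theorem \ref{thm-sigma}. In the first case, let $S$ be the support of $g-\frac\pi2$ and let $f\equiv1$. In the second case, let $S=\emptyset$.

For $n=3$, the equation $F(M)=\frac\pi2$ is equivalent to $M\in\Gamma$ and $\sigma_2(M)=1$, see \cite{WY}. If $F(M)\geq\frac\pi2$, then $F(M-cI)=\frac\pi2$ for some $c\geq0$, so $M\in\Gamma$. In both cases, therefore, every solution $U$ satisfies
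\begin{equation}\label{equ-both}
D^2U\in\Gamma\ \text{ everywhere},\qquad \sigma_2(D^2U)=f\ \text{ outside }S .
\end{equation}
Equation \eqref{equ-sigma} can be written as $\Delta u-\sqrt{|D^2u|^2+2f}=0$. So both equations have the form $\mathcal G(D^2u,x)=0$, where $\mathcal G$ is smooth and $\partial\mathcal G/\partial M$ is positive definite for all symmetric $M$. In particular, the difference of two solutions obeys the maximum principle.

We use the following existence result. Let $K$ be a smooth uniformly convex body. For every $\varphi\in C^\infty(\partial K)$, there is a solution $U\in C^\infty(\inn K)\cap C(K)$ with $U=\varphi$ on $\partial K$. For \eqref{equ-sigma}, this is due to Caffarelli--Nirenberg--Spruck \cite{CNS}, see also Trudinger \cite{Tru}. For \eqref{equ-Lag} with $\frac{(n-2)\pi}2\leq g<\frac{n\pi}2$, it follows from Bhattacharya--Mooney--Shankar \cite[Corollary 1.1]{BMS} and the Schauder theory.

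\begin{lemma}\label{lem-ext}
Let $K$ be a smooth uniformly convex body and $H$ a closed half-space. Let $K_0$ be a compact set with $S\subset K_0\subset K\cap\inn H$, and let $u$ be a solution near $K\cap H$. Then there are solutions $U_j\in C^\infty(\inn K)\cap C(K)$ that converge to $u$ uniformly on $K_0$. If a point $x_0\in\inn K\setminus H$ is given, we can also arrange that $U_j(x_0)\to+\infty$.
\end{lemma}

\begin{proof}
After a rigid motion, $H=\{t\leq0\}$ and $K_0\subset\{t\leq-\theta\}$ for some $\theta>0$. If $x_0$ is given, we may assume that $x_0=(t_0,0,0)$ with $t_0>0$. Choose $R\geq1$ with $K\subset\{|x|\leq R\}$, and let $f_0:=\max_Kf$. Extend $u|_{K\cap H}$ to a function $\tilde u\in C(\R^n)$.

Let $0<\epsilon<1$. Fix $k$ so large that Lemma \ref{lem-V} applies and $\lambda_\infty\leq\min\{\theta/2,1\}$ on $D$. We abbreviate $\rho:=\rho_\infty$. Then
\[
K_0\subset\{\rho\leq-\theta/2\},\qquad \{\rho\leq0\}\subset H .
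\]

Let $\hat x\in\mathcal B$ denote the projection of $x\in\mathcal B$ onto the wall along the $t$-axis. Consider the continuous function on $\mathcal B$ that equals $\tilde u(x)$ where $\rho\leq0$, and equals $V(x)+\tilde u(\hat x)-V(\hat x)$ where $\rho\geq0$. Let $h$ be a smooth function within $\epsilon$ of it. By Lemma \ref{lem-V}(i) and uniform continuity, there is $\delta_1>0$ such that, on $K$,
\begin{equation}\label{equ-h}
\begin{gathered}
|h-u|\leq\epsilon\ \text{ if }\rho\leq0,\qquad |h-V|\leq2\epsilon\ \text{ if }\rho\geq0,\\
|h-V|\leq3\epsilon\ \text{ if }\rho\geq-\delta_1 .
\end{gathered}
\end{equation}
For large $m$, let $U$ be the solution in $K$ with boundary values $w_m+h$, and set
\[
Y:=U-w_m,\qquad e(x):=\epsilon\big(|x|^2/R^2-1\big).
\]
Note that $-\epsilon\leq e\leq0$ on $K$. All constants below are independent of $m$.

We will use the following observation.
\begin{itemize}
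\item[$(*)$] Let $B$ be $C^2$ near $x\in\inn K$, with $D^2B(x)\in\Gamma$ and $\sigma_2(D^2B(x))>f_0$. Then $-Y-B$ has no local minimum at $x$. If $x\notin S$, neither has $Y-B$.
\end{itemize}
Indeed, in the first case we would have $D^2w_m\geq D^2U+D^2B\in\Gamma$, which contradicts $\sigma_2(D^2w_m)=0$. In the second case we would have $D^2U\geq D^2w_m+D^2B$, and then $\sigma_2(D^2U)>f_0$ by \eqref{equ-cone}. This contradicts \eqref{equ-both}.

\medskip
\noindent\textit{Step 1. There is $C_0$ such that $|Y|\leq C_0$ on $K$ for all large $m$.}

Apply $(*)$ to $B=c|x|^2$, with a large constant $c$. Minima of $Y-B$ on $S$ are also excluded. Indeed, $|D^2w_m|=\Delta w_m\to0$ uniformly on $S$, by \eqref{equ-w} and Lemma \ref{lem-limit}(i). At such a minimum we would have $D^2U\geq cI$, which is impossible once $3\arctan c>\max g$. Hence $\pm Y-B$ attain their minima on $\partial K$, where $Y=h$. This proves the claim.

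Let $C_1:=C_0+\max_{\mathcal B}|V|+1$.

\medskip
\noindent\textit{Step 2. For every fixed $\delta>0$ and all large $m$, we have $|Y-V|\leq6\epsilon$ on $K\cap\{\rho\geq\delta\}$.}

Take $m$ so large that $|V^m-V|\leq\epsilon$ and $|\rho_m-\rho|\leq\delta/4$ on $K$. The set $K_m:=K\cap\{\rho_m\geq\delta/2\}$ lies in $\{\rho\geq0\}$, so it does not meet $S$. On $K_m$, consider
\[
B_\pm:=\pm V^m-C_1e^{m(\delta/2-\rho_m)}+e-3\epsilon .
\]
We have $\pm Y\geq B_\pm$ on $K_m\cap\partial K$ by \eqref{equ-h}, and on $K\cap\{\rho_m=\delta/2\}$ by Step 1. Formula \eqref{equ-L} shows that $L_me^{-m\rho_m}=0$. Thus, by \eqref{equ-w} and Lemmas \ref{lem-limit}(iii) and \ref{lem-V}(iii),
\[
L_mB_\pm=\frac{2(n-1)\epsilon}{R^2}\Delta w_m,\qquad \Delta w_m\geq e^{m\delta/2},\qquad |D^2B_\pm|\leq Cm^C\qquad\text{on }K_m .
\]

Suppose that $Y-B_+$ has a minimum in the interior of $K_m$. At that point, $D^2U\geq M:=D^2w_m+D^2B_+$. For large $m$ the exponential terms dominate, so
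\[
\tr M>0,\qquad \sigma_2(M)=L_mB_++\sigma_2(D^2B_+)>f_0 .
\]
This contradicts \eqref{equ-cone} and \eqref{equ-both}.

Suppose that $-Y-B_-$ has an interior minimum. At that point, $D^2w_m-D^2U-D^2B_-\geq0$. Pairing with $D^2w_m\in\overline\Gamma$ gives
\[
0\leq2\sigma_2(D^2w_m)-\sigma_2(D^2w_m,D^2U)-L_mB_-<0,
\]
which is again a contradiction.

Hence $\pm Y\geq B_\pm$ on $K_m$. Where $\rho\geq\delta$, the exponential term in $B_\pm$ is at most $C_1e^{-m\delta/4}$ in absolute value. This is less than $\epsilon$ for large $m$, and the claim follows.

\medskip
\noindent\textit{Step 3. There is $\delta\in(0,\min\{\delta_1,\theta/4\}]$ such that $|Y-V|\leq9\epsilon$ on $K\cap\{\rho=-\delta\}$ for all large $m$.}

We will choose a large constant $\Lambda$, and then small constants $\delta_2\geq\delta_0>\delta>0$, in this order, with $\delta_2\leq\min\{\delta_1,\theta/4\}$. On the layer $K':=K\cap\{-\delta_2\leq\rho\leq\delta\}$, which does not meet $S$, consider
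\[
B_\pm:=\pm V+\chi(\rho)+e-7\epsilon,\qquad\text{where }\ \chi(\rho):=-\frac1\Lambda\ln\Big(1-\frac\rho{\delta_0}\Big).
\]
Then $\chi''=\Lambda\chi'^2$ and $\chi'\geq(2\Lambda\delta_2)^{-1}$ on $K'$. We require $2\Lambda\delta_2\leq1$, so that $\chi'\geq1$.

Outside $\Sigma$, we have
\[
D^2B_\pm=\chi''D\rho\otimes D\rho+M,\qquad M:=\chi'D^2\rho\pm D^2V+2\epsilon R^{-2}I .
\]
By Lemma \ref{lem-V}(ii), $|M|\leq C\chi'$ and $\tr_TM=2(n-1)\epsilon R^{-2}$. Here $C$ does not depend on $\Lambda,\delta_2,\delta_0,\delta$. Since $|D\rho|\geq1$,
\[
\sigma_2(D^2B_\pm)=\chi''|D\rho|^2\tr_TM+\sigma_2(M)\geq\big(2\epsilon R^{-2}\Lambda-C\big)\chi'^2,
\]
and $\Delta B_\pm\geq(\Lambda-C)\chi'^2$. Fix $\Lambda$ so large that $D^2B_\pm\in\Gamma$ and $\sigma_2(D^2B_\pm)>f_0$. By $(*)$, the functions $\pm Y-B_\pm$ have no interior minimum outside $\Sigma$.

Next, let $x\in\Sigma$ be an interior point of $K'$. Write $\rho=t+|\phi|$, where $\phi:=2\re\Phi(\zeta_\infty(z))$. Then $\phi(x)=0$, and $|D\phi|\geq c_0>0$ on $\mathcal B$ because $\Phi'\neq0$. With $\xi:=D\phi(x)/|D\phi(x)|$, we get
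\[
B_\pm(x+r\xi)+B_\pm(x-r\xi)-2B_\pm(x)\geq2\big(c_0\chi'-\operatorname{Lip}V\big)r+O(r^2)\quad\text{as }r\to0^+ .
\]
Fix $\delta_2$ so small that $c_0(2\Lambda\delta_2)^{-1}>\operatorname{Lip}V$. Since $Y$ is smooth, the second difference of $\pm Y-B_\pm$ is then negative for small $r$. So there is no interior minimum on $\Sigma$ either.

Finally, fix $\delta_0$ so small that $\chi(-\delta_2)\leq-C_1$. Then fix $\delta$ so small that $|\chi|\leq\epsilon$ on $[-\delta,\delta]$. For large $m$, the inequality $\pm Y\geq B_\pm$ holds on $K\cap\{\rho=-\delta_2\}$ by Step 1, on $K\cap\{\rho=\delta\}$ by Step 2, and on $K'\cap\partial K$ by \eqref{equ-h}. It therefore holds on all of $K'$. Evaluating it at $\rho=-\delta$ proves the claim.

\medskip
\noindent\textit{Step 4. Conclusion.}

For large $m$, we have $|w_m|\leq\epsilon$ on $K\cap\{\rho\leq-\delta\}$ by \eqref{equ-w}. On the part of $\partial K$ in this set, $|U-u|\leq2\epsilon$ by \eqref{equ-h}. On $K\cap\{\rho=-\delta\}$, Step 3 and \eqref{equ-h} give
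\[
|U-u|\leq|w_m|+|Y-V|+|V-h|+|h-u|\leq14\epsilon .
\]
By the maximum principle, $|U-u|\leq14\epsilon$ on $K\cap\{\rho\leq-\delta\}$, and this set contains $K_0$.

It remains to consider $x_0$. We have $|\zeta_\infty(0)|\leq ke^{-2k}$, so $\zeta_\infty(0)\notin Z$. By Lemma \ref{lem-limit}(ii), the ratio $b/a$ at $\zeta_m(0)$ tends to a limit at most $\frac14$. Hence
\[
U(x_0)\geq w_m(x_0)-C_0\geq\tfrac12m^{-2}e^{m\rho_m(x_0)}-C_0
\]
for large $m$. This tends to $+\infty$, because $\rho(x_0)\geq t_0>0$. Taking $\epsilon=1/j$ and then $m$ large gives $U_j$.
\end{proof}

\section{Proof of Theorems \ref{thm-Lag} and \ref{thm-sigma}}\label{sec-proof}

We first pass from a half-space to a large ball.

\begin{lemma}\label{lem-ball}
Let $K_0\supset S$ be a compact convex set, and let $u$ be a solution near $K_0$. For every $r>0$, the function $u$ is a uniform limit on $K_0$ of solutions defined near $K_0\cup\overline B_r$.
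\end{lemma}

\begin{proof}
Choose a compact polytope $P_0=H_1\cap\cdots\cap H_l$ that contains $K_0$ and lies in the domain of $u$, where the $H_i$ are closed half-spaces. Enlarge $r$ so that $P_0\subset B_r$, and set
\[
P_j:=\overline B_r\cap\bigcap_{i>j}H_i,\qquad j=1,\cdots,l .
\]
Then $P_{j-1}=P_j\cap H_j$ and $P_l=\overline B_r$. It suffices to approximate a solution $v$ defined near $P_{j-1}$, uniformly on $P_{j-1}$, by solutions defined near $P_j$.

For small $\theta>0$, the set $(P_j+\overline B_\theta)\cap(H_j+\overline B_\theta)$ lies in the domain of $v$. Choose a smooth uniformly convex body $K$ with $P_j\subset\inn K$ and $K\subset P_j+\overline B_\theta$. Now apply Lemma \ref{lem-ext} with the half-space $H_j+\overline B_\theta$ and the compact set $P_{j-1}$.
\end{proof}

The next lemma allows us to take limits without interior Hessian estimates.

\begin{lemma}\label{lem-smooth}
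If solutions $u_j$ converge locally uniformly to a smooth solution $u$ in an open set, then they converge in $C^\infty_{loc}$.
\end{lemma}

\begin{proof}
The differences $u_j-u$ solve $\widetilde{\mathcal G}(D^2(u_j-u),x)=0$, where $\widetilde{\mathcal G}(M,x):=\mathcal G(D^2u(x)+M,x)$. On a compactly contained ball, this operator is smooth, elliptic for all $M$, uniformly elliptic for $|M|\leq1$, and vanishes at $M=0$. By Savin's small perturbation theorem \cite[Theorem 1.1]{Savin}, solutions to such an equation with sufficiently small supremum norm satisfy a uniform $C^{2,\alpha}$ bound on the concentric ball of half the radius. The Schauder theory then gives uniform interior bounds for all derivatives, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-Lag} and \ref{thm-sigma}]
Let $u$ be a solution in $\Omega$. Let $K_0$ be a compact convex set with $S\subset K_0\subset\Omega$, and let $0<\epsilon<1$. Choose an integer $j_0\geq2$ with $K_0\subset B_{j_0}$. By Lemma \ref{lem-ball}, there is a solution $u_{j_0}$ near $\overline B_{j_0}$ with $|u_{j_0}-u|\leq\epsilon$ on $K_0$.

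Suppose that $j\geq j_0$ and that $u_j$ is a solution near $\overline B_j$. By Lemma \ref{lem-ball}, we can approximate $u_j$ on $\overline B_j$ by a solution defined near $\overline B_{j+2}$. To this solution we apply Lemma \ref{lem-ext}, with the compact set $\overline B_j$ and with
\[
K=\overline B_{j+2},\qquad H=\{t\leq j+\tfrac12\},\qquad x_0=x^j:=(j+1,0,0).
\]
If both approximations are close enough, then by Lemma \ref{lem-smooth} we obtain a solution $u_{j+1}$ in $B_{j+2}$ such that
\[
\|u_{j+1}-u_j\|_{C(\overline B_j)}+\|u_{j+1}-u_j\|_{C^j(\overline B_{j-1})}\leq2^{-j}\epsilon,\qquad u_{j+1}(x^j)\geq\omega(j+2)+1 .
\]
The sequence $u_j$ converges in $C^\infty_{loc}(\R^n)$ to a smooth function $v$ with $\mathcal G(D^2v,x)=0$. Thus $v$ is an entire solution. It satisfies $|v-u|\leq2\epsilon$ on $K_0$, and $v(x^j)\geq\omega(j+2)$ for all $j\geq j_0$. The latter gives $\max_{|x|\leq r}v\geq\omega(r)$ for all $r\geq j_0+1$.

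Now let $K_0$ exhaust $\Omega$ and let $\epsilon\to0$. The resulting entire solutions converge to $u$ locally uniformly in $\Omega$, and hence in $C^\infty_{loc}(\Omega)$ by Lemma \ref{lem-smooth}. The last assertion of Theorem \ref{thm-sigma} follows by taking for $u$ a solution to the Dirichlet problem in the unit ball.
\end{proof}

\end{document}
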